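\documentclass[10pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\oc}{\mathcal{OC}}
\newcommand{\co}{\mathcal{CO}}
\newcommand{\QH}{\mathrm{QH}}
\newcommand{\BQH}{\mathrm{BQH}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\CC}{\mathrm{CC}}
\newcommand{\KS}{\mathrm{KS}}
\newcommand{\MF}{\mathrm{MF}}
\newcommand{\Jac}{\mathrm{Jac}}
\newcommand{\perf}{\mathit{perf}}
\newcommand{\en}{\mathit{end}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\tr}{\mathrm{tr}}
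\newcommand{\ev}{\mathrm{ev}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Automatic generation of Fukaya categories without a smoothness hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ganatra and Sanda showed that a homologically smooth subcategory of the Fukaya category of a closed symplectic manifold split-generates every summand in which it is non-zero. We show, in characteristic zero, that the smoothness hypothesis can be dropped on each summand at which the big quantum cohomology ring is regular: there, any non-zero object split-generates. Moreover, a non-zero summand is a category of matrix factorizations of an isolated hypersurface singularity if and only if this regularity holds, and the potential can then be read off from Gromov--Witten invariants. The proofs depend only on formal properties of open-closed maps and bulk deformations. The results apply to all flag varieties of Picard rank one. For the coadjoint varieties of types $C$, $D$, $E_6$, $E_7$ and $F_4$, they identify the Fukaya category at the eigenvalue zero with matrix factorizations of a du Val singularity. The cubic surface shows that regularity cannot be weakened to generic semisimplicity.
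\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

A theorem of Ganatra \cite{Ga}, generalizing one of Perutz and Sheridan \cite{PSh}, reduces split-generation of the Fukaya category of a closed symplectic manifold $X$ to intrinsic properties of the candidate generators. When $X$ is monotone, it says that a full subcategory $\cA$ of the summand $\cF_w$ split-generates if it is homologically smooth and $\mathrm{rk}\,\HH^0(\cA)\geq \mathrm{rk}\,\QH^0(X)_w$. When $c_1(X)=0$, any non-zero smooth subcategory of the $\Z$-graded Fukaya category split-generates. Sanda \cite{Sa} independently proved a version with no rank condition, in which $\cA$ split-generates the summand cut out by an idempotent of quantum cohomology. To verify smoothness, or the injectivity of the closed-open map required by the criterion of \cite{Ab,AFOOO}, one normally has to compute a good part of the $A_\infty$ structure of $\cA$.

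The aim of this paper is to remove the smoothness hypothesis. We do so under a condition on the genus zero Gromov--Witten invariants of $X$, which makes no reference to $\cA$.

Let $X$ have dimension $2n$. We work over an algebraically closed field $\K$ of characteristic zero, such as the Novikov field. Write $\cF=\cF_w$ for the $\Z/2$-graded Fukaya category at a fixed value $w$ of the potential. As in \cite{Ga}, our results hold for any construction of $\cF$ having certain formal properties. These are (F1)--(F4) of \S\ref{sec:axioms}, and they are assumed throughout. The first three are those used in \cite{Ga}, and the fourth concerns bulk deformations.

A \emph{block} is a primitive idempotent $e$ of $\QH=\QH^*(X;\K)$. It determines a local factor $\QH_e$ of $\QH$, a local factor $\BQH_e$ of the even big quantum cohomology ring, and a summand $\cD_e$ of the split-closed derived category $\perf(\cF)$. We call $e$ \emph{regular} if $\BQH_e$ is a regular local ring. This depends only on three- and four-point invariants, and it does not require $\QH_e$ to be a field.

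\begin{thm}\label{thm:main}
Let $e$ be a regular block. Then every non-zero full subcategory of $\cD_e$ is homologically smooth and split-generates $\cD_e$. In particular, any one non-zero object split-generates $\cD_e$.
\end{thm}

For a full subcategory $\cA\subset\cF$, let $\cA_e\subset\cD_e$ consist of the $e$-components of its objects. Let $\QH_w$ be a direct factor of $\QH$ containing every block $e$ with $\cD_e\neq0$. For the monotone Fukaya category we take the generalized $w$-eigenspace of $c_1(X)\star-$.

\begin{thm}\label{thm:general}
Let $\cA\subset\cF_w$ be a full subcategory. Suppose that, for every block $e$ of $\QH_w$,
\begin{enumerate}
\item $\cA_e\neq0$; and
\item if $e$ is not regular, then $\cA_e$ is homologically smooth.
\end{enumerate}
Then $\cA$ is homologically smooth and split-generates $\cF_w$, and the maps
\[
\HH_{*-n}(\cA)\xrightarrow{\ \oc\ }\QH_w\xrightarrow{\ \co\ }\HH^*(\cA)
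\]
are isomorphisms.
\end{thm}

\begin{rem}
If $\cA$ is smooth, then so is each $\cA_e$, and $\HH^0(\cA)$ is the sum of those $\QH_e^{\ev}$ for which $\cA_e\neq0$ (Proposition \ref{prop:GS}). The rank inequality of \cite{Ga} is then equivalent to (1). So, over our fields, Theorem \ref{thm:general} contains \cite[Theorem 2]{Ga}. When all blocks are regular, only the non-vanishing hypothesis (1) remains.
\end{rem}

\subsection{Matrix factorizations}

Our proof also computes $\cD_e$. Let $e$ be regular, and let $r$ be the embedding dimension of $\QH^{\ev}_e$. On a general $r$-dimensional slice of the space of bulk parameters, $\BQH_e$ becomes a power series ring in $r$ cohomology classes $y_1,\dots,y_r$. The parameters of the slice are therefore power series $t_i=g_i(y)$; see Lemma \ref{lem:slice}.

\begin{thm}\label{thm:MF}
Suppose that $\cD_e\neq0$. The following are equivalent:
\begin{enumerate}
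\item[(i)] $e$ is regular;
\item[(ii)] $\cD_e$ is quasi-equivalent to the category of matrix factorizations of a formal power series with an isolated critical point.
\end{enumerate}
In that case there is a unique $W\in\K[[x_1,\dots,x_r]]$ with $W(0)=0$ and $dW=\sum_i g_i(x)\,dx_i$, and
\[
\cD_e\simeq
\begin{cases}
\MF(W)& \text{if } r\equiv n \pmod 2,\\
\MF(W+z^2)&\text{otherwise.}
\end{cases}
\]
\end{thm}

Thus, on a regular block, homological mirror symmetry follows from the existence of one non-zero object.

Perrin and Smirnov \cite{PSm} conjectured that flag varieties have regular big quantum cohomology, and proved this for the coadjoint varieties considered below. The conjecture was recently proved by Li, Liu, Yu and Zhang \cite{LLYZ}. This gives the following two consequences.

\begin{cor}\label{cor:flag}
Let $X=G/P$, with $P$ a maximal parabolic subgroup. A collection of objects split-generates $\cF_w$ as soon as it has a non-zero component in each block of $\QH_w$. Every non-zero $\cD_e$ is a category of matrix factorizations.
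\end{cor}

\begin{cor}\label{cor:coadjoint}
Let $X$ be one of the following varieties.
\[
\begin{array}{c|ccccc}
X& IG(2,2k),\ k\geq2 & OG(2,2k),\ k\geq4 & E_6/P_2&E_7/P_1&F_4/P_4\\ \hline
\text{type}&A_{k-1}&D_k&E_6&E_7&A_2
\end{array}
\]
The generalized $0$-eigenspace of $c_1(X)\star-$ is a single block $e$. There is a simply connected Lagrangian $L\subset X$ such that, for any version of $\cF_0$ having $L$ as an object, $L$ split-generates $\cD_e$, and $\cD_e$ is quasi-equivalent to the category of matrix factorizations of the du Val singularity of the indicated type.
\end{cor}

\begin{rem}[Limits of the results]
Regularity implies generic semisimplicity, but Theorem \ref{thm:main} is false under that weaker hypothesis; see \S\ref{sec:cubic}. If $c_1(X)=0$ and $n>0$, big quantum cohomology has nilpotents, and we add nothing to \cite[Theorem 1]{Ga}. Smoothness cannot be dropped there, as a circle in a two-torus shows. Regularity is necessary for the conclusion (ii) of Theorem \ref{thm:MF}. We do not know whether it is necessary for the conclusion of Theorem \ref{thm:main} when $\cD_e\neq0$.
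\end{rem}

\begin{rem}[Earlier work]
Theorem \ref{thm:main} is well known when $\QH_e=\K$; see \cite{Sh1}. Smith \cite{Sm} showed that the summand generated by a monotone torus, at an isolated critical point of its superpotential, is split-generated by any non-zero object. That argument starts from the $A_\infty$ structure of the torus, whereas we need no distinguished Lagrangian. For categories of matrix factorizations themselves, the absence of proper non-zero thick subcategories is due to Takahashi \cite{Ta}. Evans and Lekili \cite{EL} proved generation of non-semisimple summands by Lagrangian group orbits.

Theorem \ref{thm:MF} is a categorical counterpart of Hertling's theorem \cite{He} that $F$-manifolds with smooth spectral cover come from isolated hypersurface singularities. The Legendre transform used in our proof is borrowed from the description of boundary conditions in Rozansky--Witten theory by Lagrangians and their generating functions \cite{KRS,Te}.
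\end{rem}

\subsection{Overview}

Here is the idea. Regard the family of bulk deformations of an object, with parameters $t_i$, as a single $\K$-algebra $E$, and deform $E$ by the curvature $-\sum x_it_i$. This exchanges parameters with Kodaira--Spencer classes. Regularity says that the $t_i$ are functions of the old Kodaira--Spencer classes, so the new Kodaira--Spencer classes are scalars. The new family is therefore trivial apart from a scalar curvature $-W(x)$. Undoing the transform yields a tensor product of $E$ with $\MF(W)$. The compatibility of the open-closed map with pairings then forces $E$ to be semisimple, and smoothness follows.

In \S\ref{sec:qh} we discuss blocks of quantum cohomology. The algebra is in \S\ref{sec:algebra}, whose main result is the tensor decomposition, Theorem \ref{thm:splitting}. In \S\ref{sec:geometry} we list the properties of Fukaya categories that we need and recall the criterion of Ganatra and Sanda. The main results are proved in \S\ref{sec:proof}, except for the implication (ii)$\Rightarrow$(i) of Theorem \ref{thm:MF}, which is in Appendix \ref{app:converse}. Applications are given in \S\ref{sec:applications}.

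\section{Quantum cohomology and its blocks}\label{sec:qh}

The ring $\QH$ is a supercommutative Frobenius algebra for the Poincar\'e pairing $\langle-,-\rangle_X$. It is the product of the local rings $\QH_e=e\star\QH$. Each $\QH_e^{\ev}$ is a commutative local Frobenius algebra. Its socle is therefore a line, and that line lies in every non-zero ideal.

Choose a basis $\gamma_1,\dots,\gamma_m$ of $\QH^{\ev}$, with dual coordinates $t_1,\dots,t_m$. The quantum product at the bulk class $\sum t_i\gamma_i$ makes
\[
\BQH=\QH^{\ev}[[t_1,\dots,t_m]]
\]
a commutative algebra over $\K[[t_1,\dots,t_m]]$ which deforms $\QH^{\ev}$. A block $e$ lifts uniquely to an idempotent of $\BQH$, also written $e$. The factor $\BQH_e$ is a complete local ring of dimension $m$, and is finite and free over $\K[[t_1,\dots,t_m]]$.

Let $\mathfrak m$ be the maximal ideal of $\QH_e^{\ev}$, let $r=\dim\mathfrak m/\mathfrak m^2$, and let $\lambda\colon\QH^{\ev}\to\QH_e^{\ev}/\mathfrak m=\K$ be the projection.

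\begin{lem}\label{lem:slice}
If $e$ is regular, the basis can be chosen so that
\[
Q:=\BQH_e/(t_{r+1},\dots,t_m)
\]
is the power series ring on $y_i=(\gamma_i-\lambda(\gamma_i))\star e$, $1\leq i\leq r$. In $Q$ we have $t_i=g_i(y)$ with $g_i\in(y)^2$, and $Q/(g_1,\dots,g_r)=\QH^{\ev}_e$.
\end{lem}

\begin{proof}
Let $\mathfrak n$ be the maximal ideal of $\BQH_e$. The span of the $t_i$ is $(\QH^{\ev})^\vee$, and there is an exact sequence
\[
(\QH^{\ev})^\vee\to\mathfrak n/\mathfrak n^2\to\mathfrak m/\mathfrak m^2\to0 .
\]
By regularity the middle term has dimension $m$, so the kernel $U$ of the first map has dimension $r$. Consider two conditions on an $r$-dimensional subspace $V\subset\QH^{\ev}$:
\begin{itemize}
\item the annihilator of $V$ meets $U$ trivially;
\item the map $\gamma\mapsto(\gamma-\lambda(\gamma))\star e$ induces an isomorphism $V\to\mathfrak m/\mathfrak m^2$.
\end{itemize}
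Each defines a non-empty open subset of the Grassmannian, so some $V$ satisfies both. Choose the basis so that $\gamma_1,\dots,\gamma_r$ span $V$. By the first condition, $Q$ is regular of dimension $r$ and its cotangent space maps isomorphically to $\mathfrak m/\mathfrak m^2$. By the second, the $y_i$ form a regular system of parameters. The $t_i$ vanish in $\mathfrak m/\mathfrak m^2$, so they lie in $(y)^2$.
\end{proof}

\section{Categorical structures}\label{sec:algebra}

Everything is $\Z/2$-graded. In this section $A_\infty$ algebras are strictly unital, and $\CC^*(C)$ denotes the normalized Hochschild cochains of $C$ over $\K$. We write $H(C)$ for the cohomology of $C$, and $\en(L)$ for the endomorphism $A_\infty$ algebra of an object $L$.

\subsection{The Shklyarov pairing}

An element $a\in H(\en(L))$ defines a class $[a]$ in Hochschild homology. The Hochschild homology of a proper category carries a pairing $\langle-,-\rangle_{Shk}$ with the following properties; see \cite{Shk} and \cite[\S2]{Sa}.
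\begin{enumerate}
\item[(P1)] It is Morita invariant and compatible with inclusions of full subcategories. It vanishes on pairs of classes coming from mutually orthogonal subcategories.
\item[(P2)] For an algebra $C$ and $a,a'\in H(C)$, the number $\langle[a'],[a]\rangle_{Shk}$ is the supertrace of $c\mapsto\pm a'ca$ on $H(C)$.
\item[(P3)] For dg algebras, the K\"unneth isomorphism $\HH_*(C)\otimes\HH_*(C')\cong\HH_*(C\otimes C')$ preserves pairings, up to Koszul signs.
\item[(P4)] If the category is also smooth, the pairing is perfect.
\end{enumerate}

\subsection{Deformations}\label{sec:deformations}

Let $T=\K[[z_1,\dots,z_r]]$. A \emph{deformation} of an $A_\infty$ algebra $(C,\mu)$ over $T$ is an element
\[
\nu\in\mu+(z)\,\CC^{\ev}(C)[[z]]\qquad\text{with}\qquad[\nu,\nu]=0,
\]
where the bracket is Gerstenhaber's. It may have curvature $\nu^0\neq0$. We write $\HH^*(\nu)$ for the cohomology of $\CC^*(C)[[z]]$ with differential $[\nu,-]$. This is a $T$-algebra whose unit is represented by a length zero cochain $\one$. It contains the \emph{Kodaira--Spencer classes}
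\[
\KS_i(\nu)=[\partial\nu/\partial z_i].
\]
Our signs are such that, for a dg algebra with curvature $f\one$, the Maurer--Cartan equation reads $f+d\delta+\delta^2=0$. Other conventions affect only the sign of $W$.

We use two standard operations. First, for $f\in(z)$, the cochain $f\one$ commutes with $\mu$ and with all normalized cochains. So $\nu+f\one$ is a deformation with the same algebra $\HH^*$, and its Kodaira--Spencer classes are $\KS_i(\nu)+\partial_if$.

Second, the \emph{gauge transformations} $\exp(\mathrm{ad}\,k)$, for $k\in(z)\CC^{\mathrm{odd}}(C)[[z]]$, act on deformations. They commute with adding $f\one$. They induce isomorphisms of $T$-algebras on $\HH^*$ which preserve Kodaira--Spencer classes. Each is realized by a strictly unital, $T$-linear, curved $A_\infty$ isomorphism that is the identity modulo $(z)$.

\begin{lem}\label{lem:trivial}
Suppose that $H(C)\neq0$ and that $\KS_i(\nu)=-g_i\cdot1$ for some $g_1,\dots,g_r\in T$. Then $g_i=\partial_iW$ for some $W\in(z)$, and $\nu$ is gauge equivalent to $\mu-W\one$.
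\end{lem}

\begin{proof}
Let $\xi=\sum z_i\partial_i$. Since $\K$ has characteristic zero, there is a $W\in(z)$ with $\xi W=\sum z_ig_i$. Put $\nu'=\nu+W\one$. By hypothesis $\partial_i\nu+g_i\one=[\nu,h_i]$ for some cochains $h_i$. Taking $h=\sum z_ih_i$, we find that
\begin{equation}\label{eq:euler}
\xi\nu'=[\nu',h]\quad\text{for some }h\in(z)\,\CC^{\mathrm{odd}}(C)[[z]].
\end{equation}
Property \eqref{eq:euler} is preserved by any gauge transformation $G$, because $(\xi G)G^{-1}=\mathrm{ad}\,k'$ for some $k'$ with no constant term.

Suppose that $\nu'=\mu+\nu_d+\cdots$, where $\nu_d$ is homogeneous of degree $d\geq1$ in $z$ and the remaining terms have higher degree. As $h$ has no constant term, the degree $d$ part of \eqref{eq:euler} is $d\cdot\nu_d=[\mu,h_d]$. The gauge transformation generated by $h_d/d$ therefore removes $\nu_d$. The successive transformations converge, so $\nu'$ is gauge equivalent to $\mu$.

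In particular $\KS_i(\nu')=(\partial_iW-g_i)\cdot1$ vanishes in $\HH^*(\nu')\cong\HH^*(C)[[z]]$. The unit of $\HH^*(C)$ is non-zero because $H(C)\neq0$. Hence $\partial_iW=g_i$.
\end{proof}

\subsection{Koszul objects}\label{sec:koszul}

We remove curvature by passing to Koszul complexes, a familiar device (compare \cite{Dy,LV}). Let $\Lambda$ be the exterior algebra on odd variables $\theta_1,\dots,\theta_r$. It acts on itself by left multiplication, and $\End(\Lambda)$ is generated by the $\theta_i$ and the contractions $\iota_i=\partial/\partial\theta_i$. Let $\mathfrak a\subset T\otimes\Lambda$ be the ideal generated by all the $z_i$ and $\theta_i$.

Let $\nu$ be a deformation of $C$ over $T$. Cochains extend to $C[[z]]\otimes\End(\Lambda)$ by matrix multiplication. Consider an odd element
\[
\delta=\sum_i z_i\iota_i+\beta,\qquad\beta\in C\,\widehat\otimes\,\mathfrak a .
\]
For a cochain $\psi$, let $\psi^\delta$ be obtained by inserting $\delta$ among the inputs in all possible ways. This converges $z$-adically, since a product of more than $r$ of the $\theta_i$ is zero. If $\nu^\delta$ has no curvature, we call the twisted complex $N=(\Lambda,\delta)$ a \emph{Koszul object} for $\nu$. Koszul objects form an uncurved $T$-linear $A_\infty$ category, with
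\[
\en(N)=\bigl(C[[z]]\otimes\End(\Lambda),\ \nu^\delta\bigr).
\]

The map $\psi\mapsto\psi^\delta$ induces a unital homomorphism of $T$-algebras $\HH^*(\nu)\to\HH^*(\nu^\delta)$. It preserves Kodaira--Spencer classes, because
\begin{equation}\label{eq:twistKS}
\partial_i(\nu^\delta)=(\partial_i\nu)^\delta\pm[\nu^\delta,\partial_i\delta].
\end{equation}

\begin{lem}\label{lem:koszul}
Every deformation has a Koszul object. If $N$ and $N'$ are Koszul objects for gauge equivalent deformations, then $\en(N)$ and $\en(N')$ are quasi-isomorphic. The resulting isomorphism of Hochschild cohomologies over $\K$ preserves the class of $q\one$ for each $q\in T$.
\end{lem}

\begin{proof}
The commutator with $\sum z_i\iota_i$ acts on $T\otimes\Lambda$ as the Koszul differential $\partial$, with $\partial\theta_i=z_i$. By strict unitality, the equation for $\beta$ is the Maurer--Cartan equation in the curved algebra $C\,\widehat\otimes\,(T\otimes\Lambda,\partial)$. The complexes $\mathfrak a^j/\mathfrak a^{j+1}$ are acyclic for $j\geq1$, and $\beta=0$ is a solution modulo $\mathfrak a$. Given a solution modulo $\mathfrak a^j$, the $A_\infty$ relations show that its error is a cocycle in $C\otimes\mathfrak a^j/\mathfrak a^{j+1}$. This cocycle is exact, so the solution can be corrected modulo $\mathfrak a^{j+1}$. This proves existence.

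Let $\beta,\beta'$ be two solutions for the same $\nu$. They are the objects of an $A_\infty$ category whose morphism spaces are copies of $C\,\widehat\otimes\,(T\otimes\Lambda)$. This is a non-full subcategory of the category of Koszul objects. By the same acyclicity, reduction modulo $\mathfrak a$ is a quasi-isomorphism on its morphism spaces. Both objects reduce to the same object, so they are isomorphic in cohomology. Thus $\en(N)$ and $\en(N')$ both include quasi-equivalently into the $T$-linear category with objects $N,N'$. The cochain $q\one$ is a cocycle on that category, which gives the claim in this case.

Finally, the $A_\infty$ isomorphism $F$ realizing a gauge transformation takes $\delta$ to
\[
F_*\delta=\sum_{k\geq0}F^k(\delta,\dots,\delta)=\sum_iz_i\iota_i+F^0+\sum_{k\geq1}F^k(\beta,\dots,\beta),
\]
where we have used strict unitality. Since $F^0\in(z)C[[z]]$, this is again a Koszul object. Moreover $F$ induces a strictly unital $T$-linear isomorphism of endomorphism algebras, and this preserves $q\one$.
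\end{proof}

\subsection{Matrix factorizations}

Let $S=\K[[x_1,\dots,x_r]]$, and let $W\in(x)^2$ have finite-dimensional Jacobian ring $\Jac(W)=S/(\partial_1W,\dots,\partial_rW)$. Write $W=\sum x_iw_i$. Then
\[
\delta_W=\sum_i(x_i\iota_i+w_i\theta_i)
\]
defines a Koszul object for the deformation of the algebra $\K$ by the curvature $-W\one$. This is the matrix factorization known as the stabilized residue field. Let $B_W$ be its endomorphism dg algebra. The elements $x_i=[\delta_W,\theta_i]$ are exact in $B_W$.

\begin{thm}[Dyckerhoff {\cite[\S\S4--7]{Dy}}]\label{thm:dyckerhoff}
The dg algebra $B_W$ is smooth and proper over $\K$, and $\perf(B_W)\simeq\MF(W)$. The map $q\mapsto q\one$ induces an isomorphism $\Jac(W)\cong\HH^*(B_W)$. The module $\HH_*(B_W)$ is free of rank one over $\Jac(W)$ and has parity $r$.
\end{thm}

We allow $r=0$, in which case $B_W=\K$. The algebra $B_{z^2}$ is quasi-isomorphic to the Clifford algebra $\mathrm{Cl}_1$ on one odd generator, and so $B_{W+z^2}\simeq\mathrm{Cl}_1\otimes B_W$.

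\subsection{A splitting theorem}

Let $R=\K[[t_1,\dots,t_r]]$ and $Q=\K[[y_1,\dots,y_r]]$. Make $Q$ an $R$-algebra by $t_i\mapsto g_i(y)$, where $g_i\in(y)^2$ and $Q/(g_1,\dots,g_r)$ is finite-dimensional.

\begin{thm}\label{thm:splitting}
Let $A$ be an $A_\infty$ algebra with $H(A)\neq0$, and let $\mu_t$ be a deformation of $A$ over $R$. Suppose that there is a unital homomorphism of $R$-algebras
\[
\phi\colon Q\to\HH^{\ev}(\mu_t)\qquad\text{with}\qquad\phi(y_i)=\KS_i(\mu_t).
\]
Then $g_i(x)=\partial_iW$ for some $W\in(x)^3$. Moreover, there are a non-zero object $Y\in\perf(A)$, a dg algebra $E$, and a quasi-isomorphism
\[
\en(Y)\simeq E\otimes_\K B_W .
\]
For each $q\in Q$, this identifies the class in $\HH^*(\en(Y))$ induced by $\phi(q)|_{t=0}$ with the class of $q(x)\one$.
\end{thm}

\begin{proof}
\emph{Step 1: the object $Y$.} Choose a Koszul object $(\Lambda,\sum t_i\iota_i+\beta)$ for $\mu_t$, and let $(E,\mu_E)$ be its endomorphism algebra. Setting $t=0$ gives a one-sided twisted complex $Y=(\Lambda,\beta|_{t=0})$ over $A$. Thus $E=\en(Y)[[t]]$, and $\mu_E$ is an uncurved deformation of $\en(Y)$ over $R$. By \S\ref{sec:koszul}, $\phi$ induces a unital homomorphism of $R$-algebras
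\[
\phi_E\colon Q\to\HH^{\ev}(\mu_E),\qquad\phi_E(y_i)=[\partial\mu_E/\partial t_i].
\]

We check that $Y\neq0$. Write $\beta|_{t=0}=\sum a_i\theta_i+O(\theta^2)$. Consider the part of the Maurer--Cartan equation that is linear in $(t,\theta)$. It says that $a_i$ is a cocycle, cohomologous up to sign to $\partial_i\mu_t^0|_{t=0}$. So the class of $a_i$ is, up to sign, the image of $y_i$ under the ring homomorphism $Q/(g)\to\HH^*(A)\to H(A)$. In particular it is nilpotent.

Let $Y_j$ be the twisted complex obtained from $Y$ by setting $\theta_{j+1}=\dots=\theta_r=0$. Then $Y_0$ is the free module, $Y_r=Y$, and up to shift $Y_j$ is the cone of an endomorphism $f_j=\pm a_j+O(\theta)$ of $Y_{j-1}$. Filter $\hom(Y_0,Y_{j-1})$ by degree in $\theta$. The graded pieces are sums of shifted copies of $A$, on which $f_j$ acts by $\pm a_j$. Hence $f_j$ is nilpotent on $H(\hom(Y_0,Y_{j-1}))$, and so is not invertible if that group is non-zero. By induction $H(\hom(Y_0,Y))\neq0$.

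It follows also that $H(E)\neq0$, since $\en(Y)=E/(t)E$ is resolved by a finite Koszul complex of copies of $E$.

\emph{Step 2: the Legendre transform.} Now regard $E$ as an $A_\infty$ algebra over $\K$. Since $\mu_E$ is $R$-linear, the length zero cochains $t_i\one$ are cocycles. Therefore
\[
\nu=\mu_E-\sum_ix_it_i\one
\]
is a deformation of $E$ over $S=\K[[x]]$.

A normalized $R$-linear cochain vanishes when one of its inputs is $t_i\cdot1_E$, so it commutes with $t_i\one$. Thus the $R$-linear Hochschild complex of $E$, with the variables $x$ adjoined, is a subcomplex of the Hochschild complex of $\nu$. The inclusion respects cup products, as these do not involve the curvature. So $\phi_E$ extends to a unital homomorphism of $S$-algebras
\[
\Phi\colon Q[[x]]=\K[[y,x]]\to\HH^{\ev}(\nu).
\]

The operator $\partial/\partial t_i$ on $E$ is a normalized $\K$-linear cochain of length one, and
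\[
[\partial/\partial t_i,\nu]=\partial\mu_E/\partial t_i-x_i\one .
\]
Hence $\Phi(y_i-x_i)=0$. Since $q(y)-q(x)$ lies in the ideal generated by the $y_i-x_i$, we obtain
\begin{equation}\label{eq:scalar}
\Phi(q)=q(x)\cdot1\qquad\text{for all }q\in Q.
\end{equation}
Take $q=g_i$. As $\phi_E$ is $R$-linear and unital, $\Phi(g_i)=[t_i\one]$. Therefore
\[
\KS_i(\nu)=-[t_i\one]=-g_i(x)\cdot1 .
\]
By Lemma \ref{lem:trivial}, $g_i=\partial_iW$ for some $W\in(x)$, and $\nu$ is gauge equivalent to $\mu_E-W\one$. We have $W\in(x)^3$ because $g_i\in(x)^2$.

\emph{Step 3: a Koszul object for $\nu$.} The element $\delta=\sum(x_i\iota_i+t_i\theta_i)$ has square $\sum x_it_i$, so it defines a Koszul object $N$ for $\nu$. Its entries are $R[[x]]$-multiples of the unit. Twisting by $\delta$ therefore only cancels the curvature and adds to the differential the derivation $\iota_i\mapsto t_i$, $\theta_i\mapsto x_i$. Consider the strict homomorphisms
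\begin{equation}\label{eq:zigzag}
\en(Y)=E/(t)E\ \longleftarrow\ E\otimes\Lambda[\iota_1,\dots,\iota_r]\ \longrightarrow\ E[[x]]\otimes\End(\Lambda)=\en(N).
\end{equation}
The first is a quasi-isomorphism because the $t_i$ form a regular sequence on $E$. As a complex, $\en(N)$ is the completed tensor product of the middle term with the Koszul complex $(S\otimes\Lambda,\ \theta_i\mapsto x_i)$. The latter contracts continuously onto $\K$, so the second map is also a quasi-isomorphism.

Let $\psi$ be a normalized $R$-linear cocycle representing $\phi_E(q)$. Twisting by $\delta$ does not change it. It defines a cocycle on each of the three algebras in \eqref{eq:zigzag}, and these commute with the two maps. Hence the class $\phi_E(q)|_{t=0}$ on $\en(Y)$ corresponds to the image of $\Phi(q)$ in $\HH^*(\en(N))$. By \eqref{eq:scalar}, that image is the class of $q(x)\one$.

\emph{Step 4: comparison.} The element $\delta_W$ defines a Koszul object $N'$ for $\mu_E-W\one$, with $\en(N')=E\,\widehat\otimes\,B_W$. Now $B_W$ is a complex of linearly compact vector spaces with finite-dimensional cohomology, so it is continuously homotopy equivalent to its cohomology. The $S$-linear inclusion $E\otimes_\K B_W\to\en(N')$ is therefore a quasi-isomorphism.

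By Step 2 and Lemma \ref{lem:koszul}, $\en(N)\simeq\en(N')$, compatibly with the classes $q(x)\one$. Combining this with Step 3, and replacing $E$ by a quasi-isomorphic dg algebra over $\K$, proves the theorem.
\end{proof}

\section{Geometric structures}\label{sec:geometry}

\subsection{Open-closed maps and bulk deformations}\label{sec:axioms}

We require the following of $\cF$.
\begin{enumerate}
\item[(F1)] $\cF$ is a proper, cohomologically unital $A_\infty$ category. There are a unital algebra homomorphism $\co\colon\QH\to\HH^*(\cF)$ and a $\QH$-module homomorphism $\oc\colon\HH_{*-n}(\cF)\to\QH$.
\item[(F2)] The functional $\tr=\langle\oc(-),1\rangle_X$ is a weak proper Calabi--Yau structure. That is, $(a,b)\mapsto\tr([ab])$ is a perfect pairing between $H(\hom(L,L'))$ and $H(\hom(L',L))$ for all objects $L,L'$.
\item[(F3)] $\langle\oc(\sigma),\oc(\tau)\rangle_X=(-1)^{n(n+1)/2}\langle\sigma,\tau\rangle_{Shk}$.
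\item[(F4)] There are a curved deformation $\mu_t$ of $\cF$ over $\K[[t_1,\dots,t_m]]$ and a unital homomorphism of $\K[[t_1,\dots,t_m]]$-algebras $\co^{big}\colon\BQH\to\HH^{\ev}(\mu_t)$ lifting $\co$, such that
\begin{equation}\label{eq:bulk}
\co^{big}(\gamma_i)=[\partial\mu_t/\partial t_i].
\end{equation}
\end{enumerate}
By (F1) and (F2), for any full subcategory, the pairing $\tr(\psi\cap\sigma)$ identifies $\HH^*$ with the dual of $\HH_*$, and $\co$ with the dual of $\oc$; see \cite[\S4]{Ga}.

The deformation in (F4) is the bulk deformation. Objects are allowed to become obstructed in it. Identity \eqref{eq:bulk} expresses that differentiating in $t_i$ singles out one interior marked point and constrains it to $\gamma_i$, which gives the count that defines $\co^{big}(\gamma_i)$.

For the relative Fukaya category of a semipositive manifold, with $w=0$, these structures are constructed in \cite{Sh2,GS} and summarized in \cite[\S1.4]{GS}. That summary records \eqref{eq:bulk} at $t=0$; over the whole base, it is the identity behind the compatibility with connections proved there. For general closed $X$ and any $w$, see \cite{AFOOO}, where bulk classes have Novikov coefficients instead of formal ones. We use nothing about these constructions beyond (F1)--(F4).

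\subsection{Passing to a block}

The classes $\co(e)$ act on the split-closed category $\perf(\cF)$ as orthogonal central idempotents with sum one. They split it into mutually orthogonal summands $\cD_e$, where $\cD_e$ consists of the objects on which $\co(e)$ is the identity.

\begin{lem}\label{lem:block}
Properties {\rm(F1)--(F4)} hold for $\perf(\cF)$, and $\oc$ maps $\HH_*(\cD_e)$ to $\QH_e$. Let $L\in\cD_e$, and let $A$ be a strictly unital model of $\en(L)$. Then $A$ has a deformation $\mu_t$ in the sense of \S\ref{sec:deformations}, with a unital homomorphism $\BQH_e\to\HH^{\ev}(\mu_t)$ of $\K[[t_1,\dots,t_m]]$-algebras which lifts $\co$ and sends $\gamma_i\star e$ to $\KS_i(\mu_t)$.
\end{lem}

\begin{proof}
Properties (F1)--(F3) are Morita invariant. Suppose that a full subcategory $\cC\subset\cC'$ split-generates. Then restriction of Hochschild cochains is a surjective quasi-isomorphism, compatible with the bracket and the cup product. So a deformation of $\cC$ extends, order by order, to $\cC'$. Restriction remains an isomorphism on the deformed Hochschild cohomology, and it preserves Kodaira--Spencer classes. Thus (F4) is Morita invariant too.

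Property (F4) clearly passes to full subcategories, and hence to $A$. Normalized cochains form a quasi-isomorphic dg Lie subalgebra of all cochains, so a gauge transformation makes the deformation of $A$ normalized.

On $\cD_e$, the class $\co(e)$ is an idempotent endomorphism of the diagonal bimodule and a quasi-isomorphism. It therefore equals $1$, which gives the claim about $\oc$. Multiplication by $\co^{big}(e)$ on the deformed Hochschild complex of $A$ is a quasi-isomorphism modulo $(t)$, hence a quasi-isomorphism. Being idempotent, $\co^{big}(e)$ also equals $1$.
\end{proof}

\subsection{The criterion of Ganatra and Sanda}

We need their result in the following form, and include the short proof.

\begin{prop}[\cite{Ga,Sa}]\label{prop:GS}
Let $e$ be any block, and let $\cA\subset\cD_e$ be a non-zero, homologically smooth full subcategory. Then $\cA$ split-generates $\cD_e$, and $\oc\colon\HH_{*-n}(\cA)\to\QH_e$ and $\co\colon\QH_e\to\HH^*(\cA)$ are isomorphisms.
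\end{prop}

\begin{proof}
By (P4) and (F3), $\oc$ embeds $\HH_*(\cA)$ as an ideal $I\subset\QH_e$ on which the pairing is non-degenerate. By (F2), $I\neq0$. The local ring $\QH_e$ is the direct sum of the ideals $I$ and $I^\perp$, so $I=\QH_e$. By duality $\co$ is also an isomorphism.

Since $\cA$ is smooth, proper $\cA$-modules are perfect. So every object of $\cD_e$ sits in an exact triangle with an object of $\perf(\cA)$ and an object $M$ right orthogonal to $\cA$. By (F2), $M$ is also left orthogonal to $\cA$. If $M\neq0$, there is an $a\in H(\en(M))$ with $\tr([a])\neq0$. Then $\oc([a])$ is a non-zero element of $\QH_e$. By (P1) and (F3) it is orthogonal to $I=\QH_e$, which is a contradiction.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, and of {\rm(i)}$\Rightarrow${\rm(ii)} in Theorem \ref{thm:MF}]
Let $e$ be regular and let $L\in\cD_e$ be non-zero. Choose a basis as in Lemma \ref{lem:slice}. Take the deformation of $A\simeq\en(L)$ given by Lemma \ref{lem:block}, set $t_{r+1}=\dots=t_m=0$, and subtract the curvature $\sum_{i\leq r}\lambda(\gamma_i)t_i\one$. The Kodaira--Spencer classes are now the images of the $y_i$, so Theorem \ref{thm:splitting} applies.

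We obtain $W$ with $\partial_iW=g_i$, and a non-zero object $Y$ generated by $L$, such that
\[
\en(Y)\simeq E\otimes B,\qquad B=B_W .
\]
Here $\QH_e^{\ev}=Q/(g)\cong\Jac(W)$, and $\co(q)=[q(x)\one]$ on $E\otimes B$ for every $q\in\QH_e^{\ev}$. Since $\en(Y)$ is proper and non-zero, so is $E$.

\emph{We claim that $H(E)$ is semisimple.} Let $s$ span the socle of $\QH_e^{\ev}$. By (F2), there is a homogeneous $\alpha_0\in H(\en(Y))$ with $\tr([\alpha_0])\neq0$. Then $\oc([\alpha_0])$ is a non-zero element of $\QH_e^{\ev}$, so $q\star\oc([\alpha_0])=s$ for some $q$. Put $\alpha=q(x)\alpha_0$. Since $\oc$ is a module homomorphism,
\begin{equation}\label{eq:socle}
\oc([\alpha])=s,\qquad\text{where}\quad\alpha=\sum_ja_j\otimes b_j\in H(E)\otimes H(B).
\end{equation}

Let $a$ be a homogeneous element of the radical $\mathfrak r$ of $H(E)$, and let $b\in H(B)$. The $x_i$ are exact in $B$, so they annihilate $[b]\in\HH_*(B)$. This module is free of rank one over $\Jac(W)$, by Theorem \ref{thm:dyckerhoff}. Hence $[b]=s(x)\tau$ for some $\tau\in\HH_*(B)$. Put $\sigma=[a]\otimes\tau\in\HH_*(E\otimes B)$, so that $[a\otimes b]=\co(s)\cap\sigma$. Using (F1), \eqref{eq:socle}, (F3) and (P3) in turn, we get
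\begin{align*}
\tr([a\otimes b])&=\langle s,\oc(\sigma)\rangle_X
=\langle\oc([\alpha]),\oc(\sigma)\rangle_X\\
&=\pm\langle[\alpha],\sigma\rangle_{Shk}
=\sum_j\pm\langle[a_j],[a]\rangle_{Shk}\,\langle[b_j],\tau\rangle_{Shk}.
\end{align*}
The operator $c\mapsto\pm a_jca$ maps $\mathfrak r^k$ into $\mathfrak r^{k+1}$, so it is nilpotent. By (P2), every term of the sum is zero. Thus $\tr$ vanishes on the ideal $\mathfrak r\otimes H(B)$ of $H(\en(Y))$. By (F2) that ideal is zero, which proves the claim.

Since $\K$ is algebraically closed, $H(E)$ is a finite product of superalgebras of the form $\End(U)$ or $\End(U)\otimes\mathrm{Cl}_1$, with $U$ a super vector space. Such a product is separable, so every $A_\infty$ structure on it is formal. Hence $\en(Y)$ is Morita equivalent to a finite non-empty product of copies of $B_W$ and $B_{W+z^2}$. In particular it is smooth, by Theorem \ref{thm:dyckerhoff}.

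By Proposition \ref{prop:GS}, $Y$ split-generates $\cD_e$. Therefore so does $L$, and so does any full subcategory of $\cD_e$ containing $L$. All these subcategories are smooth, by Morita invariance. This proves Theorem \ref{thm:main}.

Proposition \ref{prop:GS} also shows that $\HH^*(\en(Y))\cong\QH_e$ is local. So the product above has a single factor, and $\cD_e$ is $\MF(W)$ or $\MF(W+z^2)$. In either case $\QH_e\cong\Jac(W)$ is purely even, and the isomorphism $\oc$ shows that $\HH_*(\cD_e)$ has parity $n$. By Theorem \ref{thm:dyckerhoff}, the number of variables is congruent to $n$ modulo $2$. This gives the formula in Theorem \ref{thm:MF}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
We have $\perf(\cA)=\bigoplus_e\perf(\cA_e)$ and $\perf(\cF_w)=\bigoplus_e\cD_e$, where $e$ runs over the blocks of $\QH_w$. Each $\cA_e$ is non-zero. It is smooth by Theorem \ref{thm:main} if $e$ is regular, and by hypothesis otherwise. Now apply Proposition \ref{prop:GS} to each block.
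\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Flag varieties}

\begin{proof}[Proof of Corollary \ref{cor:flag}]
By \cite[Theorem 4.4 and Remark 4.7]{LLYZ}, the big quantum cohomology ring of $G/P$, with coefficients in the algebraic closure of $\mathbb Q((q))$, is regular. Regularity of a block is a condition on the dimension of a cotangent space, so it is unaffected by passing to the Novikov field. Now apply Theorems \ref{thm:general} and \ref{thm:MF}.
\end{proof}

In particular, two Lagrangian branes in $G/P$ that have non-zero components in the same $\cD_e$ have non-zero Floer cohomology with each other. They cannot be separated by a Hamiltonian isotopy.

\subsection{Coadjoint varieties}

\begin{proof}[Proof of Corollary \ref{cor:coadjoint}]
We use three facts proved by Perrin and Smirnov; see \cite[Theorem 1.4 and Corollary 1.6]{PSm} and \cite[Theorem 1.6]{KS}. The generalized $0$-eigenspace is a single block $e$. This block is regular. The ring $\QH_e$ is the Jacobian ring of a simple singularity of the indicated type.

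A power series with such a Jacobian ring is itself, up to adding squares, the simple singularity of that type. Indeed, these singularities are recognized by their corank, their Milnor number, and the number of independent quadratic relations in the Jacobian ring. The dimension $n$ and the Fano index $N_X$ are, in the order of the table,
\[
(n,N_X)=(4k-5,\,2k-1),\quad(4k-7,\,2k-3),\quad(21,11),\quad(33,17),\quad(15,11).
\]
In each case $n$ is odd. By Theorems \ref{thm:main} and \ref{thm:MF} and Kn\"orrer periodicity, it remains to find a Lagrangian $L$ that is a non-zero object of $\cD_e$.

The varieties $IG(2,2k)$ and $F_4/P_4$ are smooth hyperplane sections of $Gr(2,2k)$ and $E_6/P_1$. The projective duals of the latter are hypersurfaces, namely the Pfaffian and the Cartan cubic. So a Lefschetz pencil of hyperplane sections has singular fibres, and we let $L\cong S^n$ be a vanishing cycle. In these two cases $2N_X>n+1$.

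In the other three cases $2N_X=n+1$, and $X$ is the projectivization of the minimal nilpotent orbit $\mathcal O\subset\mathfrak g$. Let $\mathfrak g_{\mathbb R}$ be the Hermitian real form $\mathfrak{so}(2,2k-2)$, $\mathfrak e_{6(-14)}$ or $\mathfrak e_{7(-25)}$, and put
\[
L=(\mathcal O\cap\mathfrak g_{\mathbb R})/\mathbb R^* .
\]
This is the fixed locus of an anti-symplectic involution, so it is Lagrangian. For a Hermitian form, $\mathcal O\cap\mathfrak g_{\mathbb R}$ consists of two orbits exchanged by $-1$. By the Kostant--Sekiguchi correspondence and Vergne's theorem \cite{Ve}, each is diffeomorphic to the cone of highest weight vectors in the holomorphic tangent representation of the symmetric space. Hence $L$ is homotopy equivalent to the circle bundle of $\mathcal O(-1)$ over a variety $Z$, which is respectively the quadric of dimension $2k-4$, the spinor tenfold, or $E_6/P_1$. (In the first case $L$ is the Stiefel manifold of orthonormal $2$-frames in $\mathbb R^{2k-2}$.) The hyperplane class generates $H^2(Z;\Z)$, so $L$ is $2$-connected. It does not generate the ring $H^*(Z;\mathbb Q)$, so by the Gysin sequence $L$ is not a rational homology sphere.

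In all five cases $L$ is $2$-connected. It is therefore spin and monotone, with minimal Maslov number $2N_X\geq6$ and potential $0$. The differentials in Oh's spectral sequence \cite{Oh} from $H^*(L)$ to $HF^*(L,L)$ have degree $1-2jN_X$, with $j\geq1$. For the spheres they vanish for degree reasons. In the other cases, only a differential $H^n(L)\to H^0(L)$ is possible. By Poincar\'e duality the top class is a product of classes of lower degree, so this differential vanishes by the Leibniz rule \cite{Bu}.

Hence $HF^*(L,L)\cong H^*(L)$ as $\Z/2N_X$-graded spaces. This is non-zero, and its degree $2$ part vanishes. So $c_1(X)$ acts on $L$ by zero, and $L\in\cD_e$.
\end{proof}

\begin{rem}
Each of these Lagrangians is disjoint from a smooth ample divisor: the base locus of the pencil, or a real quadric section with no real points. Being simply connected, it is exact in the complement. So it is an object of the corresponding relative Fukaya category. For $E_8/P_8$ the same argument would identify $\cD_e$ with matrix factorizations of the $E_8$ singularity, but we have not found a non-zero object.
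\end{rem}

\subsection{Generic semisimplicity is not enough}\label{sec:cubic}

Let $X$ be the monotone cubic surface. Its big quantum cohomology is generically semisimple \cite{Ba}. The subalgebra of $\QH$ generated by $c_1(X)$ is $\K[c]/(c+6)^2(c-21)$, and the eigenvalue $21$ has multiplicity one \cite[\S1.4]{Sh1}. Here we have set the Novikov parameter to one.

The Weyl group of $E_6$ acts on $\QH$ by ring automorphisms. As a representation, $\QH_{-6}$ is the sum of its invariant part $\K[c]/(c+6)^2$ and the primitive cohomology, which is irreducible of dimension $6$. The invariant part is local, so the group permutes the blocks of $\QH_{-6}$ transitively. Their span is a subrepresentation, so their number is $1$ or $7$. As $7$ does not divide the order of the group, $\QH_{-6}$ is a single block $e$.

Smoothing a cubic surface with two nodes gives two disjoint Lagrangian spheres in $X$. The open-closed map takes their units to their fundamental classes, up to sign, and these classes are non-zero and primitive. So both spheres have non-zero components in $\cD_e$. They are orthogonal, so neither split-generates $\cD_e$.

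\appendix

\section{Matrix factorizations imply regularity}\label{app:converse}

\begin{proof}[Proof of {\rm(ii)}$\Rightarrow${\rm(i)} in Theorem \ref{thm:MF}]
Suppose that $\cD_e\simeq\MF(f)$, where $f\in(z)^2\subset T=\K[[z_1,\dots,z_d]]$ has an isolated critical point. Put $B=B_f$ and $R=\K[[t_1,\dots,t_m]]$. Let $\mu_t$ be the deformation of $B$ given by Lemma \ref{lem:block}.

By Theorem \ref{thm:dyckerhoff} and Proposition \ref{prop:GS}, the map $\co\colon\QH_e\to\HH^*(B)=\Jac(f)$ is an isomorphism. Since $\BQH_e$ is free over $R$, the map $\co^{big}$ lifts to a chain map. That chain map is a quasi-isomorphism modulo $(t)$, so $\BQH_e\cong\HH^*(\mu_t)$.

For any $F\in(t)T[[t]]$, the cochain $\mu_B+F\one$ is a deformation of $B$. If $\mu_t$ agrees with such a deformation up to some order, their difference at the next order is a Hochschild cocycle. Every class in $\HH^*(B)$ has a representative $q\one$ with $q\in T$, so we can remove this difference by changing $F$ and applying a gauge transformation. By induction we may assume that $\mu_t=\mu_B+F\one$.

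The ring homomorphism $T[[t]]\to\HH^*(\mu_t)$, $q\mapsto[q\one]$, is surjective by Nakayama's lemma. It kills each $\partial_{z_j}(F-f)$, because \eqref{eq:twistKS} gives
\[
[\partial/\partial z_j,\mu_t]=\partial_{z_j}(F-f)\,\one\pm[\mu_t,\partial_{z_j}\delta_f].
\]
The quotient of $T[[t]]$ by these $d$ elements is generated over $R$ by $\dim\Jac(f)$ elements, and it surjects onto a free $R$-module of that rank. Therefore
\begin{equation}\label{eq:presentation}
\BQH_e\cong\K[[z,t]]\big/\bigl(\partial_{z_1}(F-f),\dots,\partial_{z_d}(F-f)\bigr).
\end{equation}

By \eqref{eq:bulk}, the series $\partial_{t_i}F|_{t=0}$ represent the classes $\co(\gamma_i)$, which span $\Jac(f)$. So their linear parts, together with those of the $\partial_{z_k}f$, span $(z)/(z)^2$. Up to sign, these linear parts are the columns of the Jacobian matrix at the origin of the $d$ equations in \eqref{eq:presentation}. That matrix therefore has rank $d$, and $\BQH_e$ is regular.
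\end{proof}

\end{document}
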